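\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[hidelinks]{hyperref}

\title{A Dihedral Construction of Positive Curvature\\ on Exotic $(4k-1)$-Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\SM}{\Sigma_{\mathrm M}}
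\newcommand{\Star}{\mathscr S}
\newcommand{\Fib}{\mathscr F}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge2$, we obtain strictly positive sectional curvature on
explicit subgroups of $bP_{4k}$, the group of homotopy $(4k-1)$-spheres that
bound parallelizable manifolds. These subgroups contain every element of odd
prime-power order. They generate the index-four subgroup $4\,bP_{4k}$, and
in dimensions up to $63$ all of $4\,bP_{4k}$ is positively curved. On each of
these spheres, and on the Gromoll--Meyer sphere, the moduli space of
positively curved metrics has infinitely many path components. The spheres
come from twisting a linear $\Sp(1)$-sphere near one orbit with binary
dihedral isotropy.
\end{abstract}

\section{Introduction}

The Gromoll--Meyer sphere was the first exotic sphere known to carry
nonnegative sectional curvature~\cite{GM74}. Such metrics were later found on
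the Milnor spheres~\cite{GZ00} and on all exotic seven-spheres~\cite{GKS20}.
Guo, Fang and Lu~\cite[Theorem 1.1]{GFL26} and, independently,
Ouyang~\cite{Ouy26} obtain strictly positive sectional curvature on the
Gromoll--Meyer sphere by perturbation.

He, Liu and Yau~\cite{HLY26} treat every homotopy seven-sphere by a two-disk
construction. Deng, Hu and Zhang~\cite[Proposition 5.1]{DHZ26} and
Galaz-Garc\'ia~\cite[Remark 4.4]{GG26a} extend it to all \emph{star spheres}.
These are the twisted spheres defined by equivariant maps to $\Sp(1)$, as in
the work of Dur\'an and Rigas~\cite{DR09} and Speran\c ca~\cite{Sp16}. Positive
curvature is now known on all homotopy spheres of positive scalar curvature
in dimensions $8$, $9$, $10$ and $13$~\cite{GG26a,CDNZ26,HLY26b,CDN26}, on
half of the eleven-spheres~\cite[Theorem 1.1]{DHZ26}, and on a family of
fifteen-spheres~\cite{CDZ26}. Liu, Liu and Yau~\cite{LLY26} obtain strongly
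positive curvature on many of these spheres and on further plumbing families.

The work closest to ours is that of Galaz-Garc\'ia~\cite[Corollary B]{GG26b}.
Using semifree actions and the Eells--Kuiper invariant, he finds a positively
curved exotic sphere in each dimension $n\equiv3\pmod4$ with $n\ge11$ and
$n\not\equiv255\pmod{256}$. A computer calculation covers the excluded
dimensions below $2^{16}$.

We use actions with finite isotropy groups instead, and we identify the
resulting spheres exactly. For $k\ge2$, the group $bP_{4k}$ is cyclic,
generated by the Milnor sphere $\SM$, and has order
\begin{equation}\label{eq:order}
 |bP_{4k}|=a_k\,2^{2k-2}(2^{2k-1}-1)\operatorname{num}(|B_{2k}|/4k).
\end{equation}
Here $a_k$ is $1$ for even $k$ and $2$ for odd $k$, and $B_{2k}$ is a
Bernoulli number. The boundary of a parallelizable manifold of signature
$8j$, if it is a homotopy sphere, is $j\SM$~\cite{KM63}.

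\begin{theorem}\label{thm:main}
Let $k\ge2$, and let $\mu$ be one of the integers
\[
 \frac{9^{k-1}-1}{2},\qquad
 \frac{9^{k-2}-1}{2}\quad(k\ge3),\qquad
 \frac{2k(k-1)}{3}\quad(k\ge3,\ 2k-1\text{ prime}).
\]
Then every multiple of $\mu\SM$ in $bP_{4k}$ admits an $\Sp(1)$-invariant
metric of strictly positive sectional curvature. On each such sphere, the
moduli space of metrics of positive sectional curvature has infinitely many
path components.
\end{theorem}

The order \eqref{eq:order} is at least $k^{(2-o(1))k}$, whereas $\mu<9^k$.
Thus $|bP_{4k}|^{1-o(1)}$ of these spheres are positively curved. When $2k-1$
is prime, the proportion exceeds $1/k^2$. Comparing the first two values of
$\mu$ gives statements that do not involve $\mu$.

\begin{corollary}\label{cor:main}
Let $k\ge2$.
\begin{enumerate}
\item Every element of $4\,bP_{4k}$ of prime-power order admits positive
sectional curvature. This includes every element of $bP_{4k}$ of odd
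prime-power order. In particular, every dimension $4k-1\ge7$ contains a
positively curved exotic sphere.
\item Every element of $4\,bP_{4k}$ is a connected sum of two positively
curved homotopy spheres.
\item If $4k-1\le63$, every element of $4\,bP_{4k}$ admits positive sectional
curvature.
\end{enumerate}
\end{corollary}

For example, in dimension $27$ we obtain $16{,}775{,}168$ oriented smooth
types; the lower bound in \cite[Section 1]{GG26b} is $1{,}048{,}448$. In
dimensions $7$ and $11$, the earlier existence results cover larger
subgroups than ours. In dimension seven we add the following.

\begin{corollary}\label{cor:seven}
On the Gromoll--Meyer sphere, and on every homotopy seven-sphere, the moduli
space of metrics of positive sectional curvature has infinitely many path
components.
\end{corollary}

The natural goal is positive sectional curvature on all of $bP_{4k}$, where
Wraith~\cite{Wr97,Wr11} proved existence and the moduli statement for
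positive Ricci curvature. We do not reach it. Every $\mu$ above is divisible
by four, and for general $k$ we do not remove the odd common factors of $\mu$
and $|bP_{4k}|$. Nor do we extend the approximation statement of
\cite[Theorem 1.1]{GFL26} to our metrics.

In the semifree construction, the obstructions to building the twisting map
lie in the homotopy groups of $S^3$. They are removed by multiplying by many
small primes, including a large power of two~\cite[Section 1]{GG26b}. Our
twist is supported near one orbit with binary dihedral isotropy of order
$4m$, where $m$ is an odd prime, and it becomes trivial on an $m$-fold cover.
All obstructions are then killed by a power of $m$. The same cover shows that
a multiple of the twisted sphere bounds a parallelizable manifold, and the
$G$-signature theorem evaluates its signature as a cotangent sum. Since $3$
never divides $|bP_{4k}|$, the choice $m=3$ loses nothing to obstructions.
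Finite isotropy and trigonometric sums also determine the seven-dimensional
smooth types in~\cite{GKS20}.

\medskip
\noindent\textbf{The role of AI in this work.}
An AI language model produced the construction and the proofs. No step
relies on a computer calculation.

\noindent\textbf{Paper organization.}
Section~\ref{sec:spheres} introduces the spheres and the dihedral orbit.
Section~\ref{sec:argument} deduces the main results from two propositions,
which are proved in Sections~\ref{sec:map} and~\ref{sec:signature}.
Section~\ref{sec:computations} evaluates the cotangent sums.
Appendix~\ref{app:curvature} contains a proof of the curvature theorem for
star spheres.

\section{The spheres and the dihedral orbit}\label{sec:spheres}

Put $K=\Sp(1)$, $T=\{e^{\qi\theta}\}\subset K$ and $n=4k-1$. Let $V$ be an
oriented $n$-dimensional orthogonal representation of $K$. A map into $K$ is
called \emph{equivariant} if it is equivariant for the conjugation action on
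$K$. For a smooth equivariant map $\alpha:S(V)\to K$, define
\[
 f_\alpha(x)=\alpha(x)x,\qquad \Sigma_\alpha=D(V)\cup_{f_\alpha}D(V).
\]
Equivariance gives $f_\beta\circ f_\alpha=f_{\alpha\beta}$. Hence $f_\alpha$
is a $K$-equivariant diffeomorphism. It preserves
orientation~\cite[Lemma 2.1]{GG26b}; for our maps this is clear, since they
are the identity on an open set. The star sphere $\Sigma_\alpha$ has a
$K$-action fixing the two disk centres. Taking the connected sum at these
points gives an equivariant diffeomorphism
\begin{equation}\label{eq:sum}
 \Sigma_\alpha\#\Sigma_\beta\cong\Sigma_{\alpha\beta}.
\end{equation}
The star spheres of a fixed $V$ therefore form a subgroup $\Star(V)$ of the
finite group $\Theta_n$ of oriented homotopy spheres.

\begin{theorem}[\cite{HLY26,DHZ26,GG26a}]\label{thm:star}
Every star sphere $\Sigma_\alpha$ has a $K$-invariant metric of strictly
positive sectional curvature.
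\end{theorem}

We need the invariance of the metric, so we include a proof in
Appendix~\ref{app:curvature}.

Fix an odd prime $m$, an odd integer $\ell$ with $m\le\ell<2m$, and an
integer $b\ge0$. Let $\mathcal H_\ell$ be the space of harmonic polynomials
of degree $\ell$ on $\R^3=\im\HH$, and let $K$ act on $\HH$ by left
multiplication. Our representation is
\begin{equation}\label{eq:V}
 V=\mathcal H_\ell\oplus\HH^b,\qquad n=2\ell+1+4b.
\end{equation}
Set
\[
 \zeta=e^{2\pi\qi/m},\qquad \Gamma=\langle\zeta,\qj\rangle,\qquad
 C=\langle\qj\rangle\cong\Z/4.
\]
The binary dihedral group $\Gamma=\langle\zeta\rangle\rtimes C$ has order
$4m$. Its noncentral elements are the conjugates of $\pm\qj$ and the elements
$e^{\qi\theta}$ with $\theta$ in
\[
 \mathcal A=\{\pi t/m:\ t\in\Z,\ 0<t<2m,\ t\ne m\}.
\]
Let $\sigma$ be the real line on which $T$ acts trivially and $\qj$ acts by
$-1$. Let $\C_\nu$ be the plane on which $e^{\qi\theta}$ acts by
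$e^{2i\nu\theta}$ and $\qj$ acts by a reflection.

\begin{lemma}\label{lem:slice}
There is a point $x_0\in S(V)$ with isotropy group $\Gamma$ and slice
representation
\begin{equation}\label{eq:slice}
 N=\sigma\oplus\bigoplus_{2\le\nu\le\ell,\ \nu\ne m}\C_\nu\oplus\HH^b.
\end{equation}
For $\theta\in\mathcal A$, the fixed subspace of $e^{\qi\theta}$ in $N$ is
$\sigma$.
\end{lemma}
\begin{proof}
Since $\ell$ is odd, the weight decomposition is
$\mathcal H_\ell=\sigma\oplus\C_1\oplus\dots\oplus\C_\ell$. Take a unit vector
$x_0\in\C_m$ fixed by $\qj$. Its stabilizer in $\SO(3)$ contains the dihedral
group $D_m$, and it contains exactly $m$ rotations about the $\qi$-axis. By
the classification of closed subgroups of $\SO(3)$, a larger stabilizer could
only be octahedral with $m=3$, or icosahedral with $m\le5$. The first odd
degrees in which these groups have invariants are $9$ and $15$, respectively.
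Both are excluded by $\ell<2m$.

As $\Gamma$-modules, $\C_m=\R x_0\oplus\sigma$, and the tangent space of the
orbit is $\im\HH=\sigma\oplus\C_1$. Removing the orbit directions and
$\R x_0$ leaves \eqref{eq:slice}. No index $\nu$ in \eqref{eq:slice} is
divisible by $m$, and $K$ acts freely on $\HH^b\setminus0$. This gives the
last assertion.
\end{proof}

Identify a closed invariant tube around $Kx_0$ with $U=K\times_\Gamma D(N)$.
A smooth $\Gamma$-equivariant map $a:D(N)\to K$ that equals $1$ near the
boundary defines an equivariant map $\alpha$, equal to $1$ outside $U$, by
\begin{equation}\label{eq:twist}
 \alpha[q,v]=q\,a(v)\,q^{-1}.
 \qquad\text{Then}\qquad f_\alpha[q,v]=[q\,a(v),v].
\end{equation}
On $D(\sigma)$, the map $a$ takes values in the centralizer $T$ of $\zeta$.
It is therefore a loop in $T$.

\section{The twisting argument}\label{sec:argument}

Define
\begin{equation}\label{eq:tau}
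 \Phi(\theta)=\cot^{2b+1}\frac\theta2\,\csc^2\frac\theta2
   \prod_{2\le\nu\le\ell,\ \nu\ne m}\cot\nu\theta,
 \qquad
 \tau(m,\ell,b)=\frac1{16}\sum_{\theta\in\mathcal A}\Phi(\theta).
\end{equation}
The next two sections establish the following statements.

\begin{proposition}\label{prop:map}
There is a smooth $\Gamma$-equivariant map $a:D(N)\to K$, equal to $1$ near
the boundary, with these properties.
\begin{enumerate}
\item The loop $a|_{D(\sigma)}$ in $T$ has degree $\pm d$, where $d$ is a
power of $m$.
\item The map $a$ is homotopic to $1$, relative to a neighborhood of the
boundary, through smooth $C$-equivariant maps.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:signature}
For such a map $a$ and all sufficiently large $c$, the number
$m^{c-1}d\,\tau(m,\ell,b)$ is an integer, and
\[
 m^c\,\Sigma_\alpha=\pm\,m^{c-1}d\,\tau(m,\ell,b)\,\SM
 \qquad\text{in }\Theta_n.
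\]
\end{proposition}

Section~\ref{sec:computations} gives the values
\begin{equation}\label{eq:values}
 \tau(3,3,b)=-\frac{9^{b+1}-1}{2\cdot3^{b+2}},\qquad
 \tau(3,5,b)=\frac{9^{b+1}-1}{2\cdot3^{b+3}},\qquad
 \tau(m,m,0)=\pm\frac{m^2-1}{6m}.
\end{equation}

To distinguish metrics we use the invariant $s(\Sigma,g)$ of Kreck and
Stolz~\cite[Section 2]{KS93}, defined for metrics of positive scalar
curvature on homotopy $(4k-1)$-spheres. Its absolute value is constant on
path components of the moduli space. Suppose a compact spin manifold $W$,
with a metric that is a product near the boundary, bounds a union of such
spheres. Then the sum of their $s$-invariants is the Dirac index of $W$ plus
a linear combination of the signature and the decomposable Pontryagin numbers
of $W$. The index vanishes if $W$ has positive scalar curvature. Taking $W$
parallelizable gives
\begin{equation}\label{eq:s}
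 s(j\SM,g)\equiv\pm\frac{j}{D_k}\pmod\Z,\qquad D_k=2^{2k-2}(2^{2k-1}-1).
\end{equation}

\begin{lemma}\label{lem:moduli}
Let $V$ be any $n$-dimensional representation of $K$. Suppose $\Star(V)$
contains $j\SM$ with $D_k\nmid j$. Then the moduli space of positively curved
metrics on every sphere in $\Star(V)$ has infinitely many path components.
\end{lemma}
\begin{proof}
For each $\alpha$, choose a metric $g_\alpha$ as in Theorem~\ref{thm:star},
and put $s(\alpha)=s(\Sigma_\alpha,g_\alpha)$. We claim that
$s(\alpha\beta)=s(\alpha)+s(\beta)$.

Let $W$ be the trace of the equivariant connected sum \eqref{eq:sum}. Give it
a $K$-invariant metric that is a product near the boundary and restricts
there to $g_\alpha$, $g_\beta$ and $g_{\alpha\beta}$. On a closed manifold
with an effective isometric action of a compact connected nonabelian group,
some Cheeger deformation has positive scalar curvature. This is the form of
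the Lawson--Yau theorem proved in~\cite[Theorem 7.1]{CSS18}. Apply it to the
double of $W$, with the group $K$ or $K/\{\pm1\}$. The deformation keeps the
product collars. It moves the three boundary metrics through metrics of
positive sectional curvature, so their $s$-invariants do not change. The index
of $W$ now vanishes. Its signature and Pontryagin classes vanish as well,
since $W$ is homotopy equivalent to a wedge of $n$-spheres. The claim follows.

Choose $\alpha$ with $\Sigma_\alpha=j\SM$, and let $o$ be the order of this
sphere. By \eqref{eq:s}, $s(\alpha)\ne0$. For any $\beta$, the spheres
$\Sigma_{\beta\alpha^{ot}}$, $t\ge0$, are all diffeomorphic to $\Sigma_\beta$.
Their invariants $s(\beta)+ot\,s(\alpha)$ take infinitely many absolute values.
\end{proof}

\begin{proof}[Proof of the main results]
For the three values of $\mu$, take respectively
\[
 (m,\ell,b)=(3,3,k-2),\qquad(3,5,k-3),\qquad(2k-1,2k-1,0).
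\]
In each case \eqref{eq:V} has dimension $4k-1$.
Propositions~\ref{prop:map} and~\ref{prop:signature}, together with
\eqref{eq:values}, show that $m^e\mu\SM\in\Star(V)$ for some $e\ge0$.

The prime $m$ does not divide \eqref{eq:order}. For $m=3$, we have
$2^{2k-1}-1\equiv1\pmod3$, and $3$ divides the denominator of $B_{2k}$ by the
von Staudt--Clausen theorem. For $m=2k-1\ge5$, Fermat's and Kummer's
congruences give $2^m-1\equiv1$ and $B_{m+1}/(m+1)\equiv B_2/2=1/12$ modulo
$m$. Hence $\mu\SM\in\Star(V)$. Theorem~\ref{thm:star} supplies the metrics.
Since $0<\mu<16^{k-1}<D_k$, Lemma~\ref{lem:moduli} completes the proof of
Theorem~\ref{thm:main}.

For $k=2$ we have $\mu=4$, which gives Corollary~\ref{cor:main}. For $k\ge3$,
the first two values of $\mu$ have greatest common divisor $(9-1)/2=4$. This
proves part (2). It also shows that for each prime $p$, one of the two
subgroups contains the $p$-primary part of $4\,bP_{4k}$. That group is
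nontrivial by \eqref{eq:order}, so part (1) follows. Part (3) is checked in
Section~\ref{sec:table}.

Finally, the Gromoll--Meyer sphere generates $\Theta_7=bP_8$ and is a star
sphere for the conjugation action on $\im\HH\oplus\HH$; see
\cite[Theorem 1]{DPR10} and \cite[Section 1]{GG26b}. Thus $\Star(V)=\Theta_7$
for this representation. Lemma~\ref{lem:moduli} with $j=1$ proves
Corollary~\ref{cor:seven}.
\end{proof}

\section{The equivariant map near the dihedral orbit}\label{sec:map}

We construct the map and its null-homotopy together. Let
$X=D(N)/S(N)=N\cup\{\infty\}$, based at $\infty$. Let $G$ be the graph with
two vertices $0$ and $*$, joined by $m$ edges indexed by $\Gamma/C$. The group
$\Gamma$ fixes the vertices and permutes the edges. Take $*$ as the base
point and put
\[
 X'=X\wedge G.
\]
A based $\Gamma$-map $X'\to(K,1)$ restricts to a $\Gamma$-map on
$X=X\wedge\{0,*\}$. Along the edge fixed by $C$, it gives a based
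$C$-equivariant null-homotopy of that map.

\begin{lemma}\label{lem:acyclic}
The reduced integral homology groups of $X'/\Gamma$ are finite $m$-groups.
\end{lemma}
\begin{proof}
The reduced homology of $X'$ is $\widetilde H_{n-4}(X)\otimes H_1(G)$. The
element $\zeta$ acts trivially on the first factor. The second factor is the
augmentation submodule of $\Z[\Gamma/C]$, which has no nonzero
$\zeta$-invariant element. By transfer, $X'/\langle\zeta\rangle$ is
$\Z[1/m]$-acyclic.

It remains to divide by a group of order four. Transfer preserves acyclicity
over $\Q$ and over $\Z/p$ for odd $p\ne m$. By Smith theory, the quotient of a
finite $\Z/2$-acyclic complex by a cellular involution is
$\Z/2$-acyclic~\cite[Chapter III]{Br72}. Apply this twice. The finite complex
$X'/\Gamma$ is therefore $\Z[1/m]$-acyclic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
Let $B\subset X'$ be the subcomplex of points with noncentral isotropy. An
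element $e^{\qi\theta}$, $\theta\in\mathcal A$, fixes only the vertices of
$G$. By Lemma~\ref{lem:slice}, its fixed set in $X'$ is the circle
$S^\sigma=\sigma\cup\{\infty\}$. The element $\qj$ fixes exactly one edge of
$G$, so its fixed set $J=X^{\qj}\wedge G^{\qj}$ is a cone. Thus
\[
 B=S^\sigma\cup\bigcup_{\gamma\in\Gamma/C}\gamma J.
\]
Any two of these pieces meet only in the two $\Gamma$-fixed points: the
origin $o$ of $N$ and the base point. The quotient $B/\Gamma$ is the cone $J$
with an arc attached at two points. It is homotopy equivalent to a circle.

Define a map on $S^\sigma$ by
\[
 a_0(t)=\exp\bigl(\qi(\pi+2\arctan t)\bigr),\qquad t\in\sigma.
\]
This loop in $T$ has degree one. It satisfies $a_0(o)=-1$, $a_0(\infty)=1$ and
$a_0(-t)=\qj a_0(t)\qj^{-1}$, so it is $\Gamma$-equivariant. On $J$, put
$a_0=\exp(\pi\qj u)$, where $u:J\to[0,1]$ is continuous, equals $1$ at $o$,
and vanishes at the base point. These values commute with $C$. Hence $a_0$
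extends to a based $\Gamma$-map $B\to K$.

We extend over the remaining cells by induction on their dimension. Their
isotropy groups lie in $\{\pm1\}$, which acts trivially on $K$. Also, $\Gamma$
acts trivially on $\pi_q(K)$, because $K$ is connected. The obstruction to
extending from the relative $q$-skeleton, after a change on the $q$-cells,
therefore lies in
\[
 H^{q+1}\bigl(X'/\Gamma,\,B/\Gamma;\ \pi_q(K)\bigr).
\]
For $q\le2$ the coefficient group is zero. For $q\ge3$, we have
$H_q(X'/\Gamma,B/\Gamma)=H_q(X'/\Gamma)$, since $B/\Gamma\simeq S^1$. By
Lemma~\ref{lem:acyclic} and the universal coefficient theorem, the
obstruction group is killed by a power $m^e$.

Replace the map already constructed by its pointwise $m^e$-th power. This is
again equivariant. It multiplies the obstruction by $m^e$, because pointwise
multiplication induces addition in $\pi_q(K)$. The extension then exists.
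After finitely many steps we obtain a based $\Gamma$-map $X'\to K$ whose
restriction to $S^\sigma$ is $a_0^d$, with $d$ a power of $m$.

Restrict it to $X$ and to the edge fixed by $C$. A radial rescaling makes the
map and its null-homotopy equal to $1$ near $\partial D(N)$. Equivariant
smooth approximation~\cite[Theorem VI.4.2]{Br72} finishes the proof.
\end{proof}

\section{The signature of a framed filling}\label{sec:signature}

We first replace $\Sigma_\alpha$ by a closed manifold with a $\Gamma$-cover.
Put
\[
 \widehat Z=K\times D(N\oplus\R),\qquad \gamma(q,v)=(q\gamma^{-1},\gamma v).
\]
Regard $D(N)$ as a hemisphere in $S(N\oplus\R)$, and extend $a$ by $1$. Glue
two copies of $\widehat Z$ by $(q,v)\mapsto(q\,a(v),v)$ to obtain a closed
free $\Gamma$-manifold $\widehat Y$. Write
\[
 Z=\widehat Z/\Gamma,\qquad Y=\widehat Y/\Gamma,\qquad
 \widetilde Z=\widehat Z/C,\qquad \widetilde Y=\widehat Y/C.
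\]
We view $Z\subset Y$ as the first copy. The manifold $Z$ is also the tube
around $Kx_0$ in $S^n=S(V\oplus\R)$, and it inherits a stable framing from
$S^n$. By \eqref{eq:twist}, removing this tube from $S^n$ and inserting
$Y\setminus\operatorname{int}Z$ produces $\pm\Sigma_\alpha$.

Replacing the fibre $K$ by $\HH$ in the same gluing gives an equivariant
vector bundle
\[
 E\longrightarrow S(N\oplus\R^2)=S^{n-3},\qquad \widehat Y=\partial D(E).
\]
By Proposition~\ref{prop:map}(2), $\widehat Y$ is $C$-equivariantly
diffeomorphic to the double $\partial(\widehat Z\times I)$, by a map that is
the identity on the first copy of $\widehat Z$. In particular, $E$ is trivial
as a vector bundle.

\subsection{Framings away from $m$}

Let $\Fib$ be the homotopy fibre of the localization $B\SO\to B\SO[1/m]$. An
\emph{$m$-framing} of a manifold is a lift of its stable normal map to
$\Fib$. Equivalently, it is a null-homotopy of the composite map to
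$B\SO[1/m]$. Write $\Omega^{\Fib}_*$ for the associated bordism theory. We use
three facts.

First, an $m$-framed manifold has zero rational Pontryagin classes. If it is
closed, its signature is zero.

Second, the nonzero homotopy groups of $\Fib$ are copies of $\Z/m^\infty$ in
degrees congruent to $3$ modulo $4$. Hence $\Fib$ is simply connected and
$\Z[1/m]$-acyclic. By the Thom isomorphism,
$\Omega^{\rm fr}_*\to\Omega^{\Fib}_*$ is an isomorphism after inverting $m$.

Third, a map of finite complexes that is an isomorphism on $\Z[1/m]$-homology
induces a weak equivalence of the spaces of maps into $B\SO[1/m]$. So if a
covering has this property, pullback is a bijection on homotopy classes of
$m$-framings.

\begin{lemma}\label{lem:bound}
The manifold $Y$ has an $m$-framing extending the framing of $Z$. For some
$c$, the disjoint union of $m^c$ copies of $Y$ bounds an $m$-framed manifold
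$W$ over which the $\Gamma$-cover $\widehat Y\to Y$ extends.
\end{lemma}
\begin{proof}
The covering $K/C\to K/\Gamma$ of oriented three-manifolds has degree $m$. It
is an isomorphism on $H_1$, because $C\to\Gamma^{\rm ab}$ is bijective, and
both second homology groups vanish. Thus it is an isomorphism on
$\Z[1/m]$-homology. The same holds for $\widetilde Z\to Z$, and for
$(\widetilde Z,\partial\widetilde Z)\to(Z,\partial Z)$ by the Thom
isomorphism. Excision and the five lemma give it for $\widetilde Y\to Y$.

Pull the framing of $Z$ back to $\widetilde Z\times I$. This frames
$\widetilde Y=\partial(\widetilde Z\times I)$ and makes it null-bordant over
$BC$. By the third fact, this framing descends to an $m$-framing of $Y$, which
agrees with the given one on $Z$.

The transfer $\Omega^{\Fib}_n(B\Gamma)\to\Omega^{\Fib}_n(BC)$ sends $[Y]$ to
$[\widetilde Y]=0$. It is induced by a stable map $B\Gamma_+\to BC_+$. The
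composite of this map with the projection to $B\Gamma_+$ is multiplication by
$m$ on integral homology, so it is an equivalence after inverting $m$. The
kernel of the transfer therefore consists of $m$-power torsion.
\end{proof}

\subsection{The fixed-point calculation}

Let $\widehat W\to W$ be the $\Gamma$-cover in Lemma~\ref{lem:bound}. Taking
invariants in rational cohomology gives
\begin{equation}\label{eq:average}
 \sign W=\frac1{4m}\sum_{g\in\Gamma}\sign(g,\widehat W).
\end{equation}
We use the $G$-signature theorem~\cite[Section 6]{AS68}, in the form given
in~\cite{HZ74}. On a closed oriented manifold, $\sign(g,\cdot)$ is a sum of
contributions from the fixed components of $g$. Suppose a component is a
surface $S$ whose normal bundle is a sum of complex line bundles, with first
Chern classes $x_j$, on which $g$ acts by $e^{i\theta_j}$. Its contribution is
\begin{equation}\label{eq:G-signature}
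 \Bigl\langle\prod_j\coth\bigl(x_j+i\theta_j/2\bigr),[S]\Bigr\rangle.
\end{equation}

\begin{lemma}\label{lem:signW}
The signature of $W$ is $\pm8\,m^{c-1}d\,\tau(m,\ell,b)$.
\end{lemma}
\begin{proof}
First let $g\in C$. Close up $\widehat W$ with $m^c$ copies of
$\widehat Z\times I$. The result is a closed $m$-framed manifold with a free
$C$-action. Its $g$-signature vanishes, by the first fact above if $g=1$, and
by the $G$-signature theorem otherwise. The added pieces are homotopy
equivalent to $S^3$, so they have no cohomology in degree $2k$. Novikov
additivity gives $\sign(g,\widehat W)=0$. The same holds for all conjugates of
$g$.

Now let $g=e^{\qi\theta}$ with $\theta\in\mathcal A$. Close up $\widehat W$
with $m^c$ copies of $D(E)$. Since $E$ is trivial, the intersection form of
$D(E)$ is zero. Thus $\sign(g,\widehat W)$ is $\pm m^c$ times the fixed-point
contribution of $D(E)$.

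By Lemma~\ref{lem:slice}, the fixed set in $D(E)$ is the two-sphere
$S=S(\sigma\oplus\R^2)$ in the zero section. Its normal bundle in the zero
section is a product, with rotation angles $2\nu\theta$ on $\C_\nu$ and
$\theta$ on $\HH^b=\C^{2b}$. Over $S$, both $g$ and the clutching map act on
the fibre $\HH$ by right multiplication by elements of $T$. Using right
multiplication by $\qi$ as the complex structure, we obtain
\[
 E|_S=L\oplus L,\qquad \langle c_1(L),[S]\rangle=\pm d,
\]
with $g$ acting by the scalar $e^{-i\theta}$. These complex structures, and
hence the orientation of $S$, do not depend on $\theta$.

We have $\coth(iy)=-i\cot y$ and
\[
 \frac{d}{dx}\Big|_{x=0}\coth^2(x-i\theta/2)
 =2i\cot\frac\theta2\,\csc^2\frac\theta2.
\]
There are $\ell-2+2b$ further factors in \eqref{eq:G-signature}, an odd
number. The contribution is therefore $\pm2d\,\Phi(\theta)$, with a sign
independent of $\theta$. Substitution in \eqref{eq:average} gives
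$\sign W=\pm m^c\cdot2d\cdot16\tau/(4m)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signature}]
Glue $S^n\times[-1,0]$ to $Y\times[0,1]$ along $Z\times\{0\}$. The result is
an $m$-framed manifold $A$ whose boundary components are $S^n$, $Y$ and
$\pm\Sigma_\alpha$. Since $E$ is trivial, $H^*(Y;\Q)\to H^*(Z;\Q)$ is onto.
The Mayer--Vietoris sequence then shows that $H^{2k}(A;\Q)$ injects into
$H^{2k}(Y;\Q)$. Hence the intersection form of $A$ is zero.

Attach $m^c$ copies of $A$ to $W$, fill the standard spheres by framed disks,
and join the remaining boundary components by one-handles. We obtain an
$m$-framed manifold $W'$ with
\[
 \partial W'=\pm m^c\Sigma_\alpha,\qquad
 \sign W'=\pm8\,m^{c-1}d\,\tau(m,\ell,b).
\]
Taking the boundary connected sum of $m$ copies of $W'$ increases $c$ by one.

Homotopy spheres are stably parallelizable~\cite[Theorem 3.1]{KM63}. The
$m$-framings of $\partial W'$ form a torsor under $\pi_{n+1}(B\SO)[1/m]$, and
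those coming from framings form a coset of $\pi_{n+1}(B\SO)$. These
differences add under connected sum. After increasing $c$, we may therefore
assume that the $m$-framing of $\partial W'$ comes from a framing. The
resulting framed bordism class maps to zero in $\Omega^{\Fib}_n$, so it is
killed by a power of $m$. After increasing $c$ again, $\partial W'$ bounds a
framed manifold $P$ inducing this framing.

The closed manifold $W'\cup(-P)$ is $m$-framed. Thus $\sign P=\sign W'$, and
$\partial W'=\frac18(\sign P)\SM$.
\end{proof}

\section{Exact computations}\label{sec:computations}

\subsection{The cotangent sums}

The function $\Phi$ is even, since it contains $2b+1+\ell-2$ cotangent
factors. For $m=\ell=3$,
\[
 \Phi(\pi/3)=-4\cdot3^b,\qquad \Phi(2\pi/3)=4\cdot3^{-b-2}.
\]
Each value occurs twice in \eqref{eq:tau}. This gives the first formula in
\eqref{eq:values}. Passing to $\ell=5$ multiplies both values by
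$\cot4\theta\cot5\theta=-1/3$, which gives the second.

For $\ell=m$ and $b=0$, use
$\prod_{\nu=1}^{m-1}\cot\nu\theta=(-1)^{(m-1)/2}/m$, valid for all
$\theta\in\mathcal A$. Then
\[
 (-1)^{(m-1)/2}\,m\,\Phi(\theta)
 =\cot\frac\theta2\,\csc^2\frac\theta2\,\tan\theta
 =2\sec\theta+2\csc^2\frac\theta2.
\]
The secants cancel under $\theta\mapsto\theta+\pi$. The classical identity
$\sum_{t=1}^{2m-1}\csc^2(\pi t/2m)=(4m^2-1)/3$, with the term $t=m$ removed,
gives $\sum_{\mathcal A}\csc^2(\theta/2)=4(m^2-1)/3$. This proves the third
formula.

We also need $m=\ell=5$ with $b$ even. Put $\phi=(1+\sqrt5)/2$. From
$\cot^2(\pi/5)=\phi^3/\sqrt5$ and $\cot(\pi/5)\cot(2\pi/5)=1/\sqrt5$ we get
\[
 \Phi(2\pi/5)=4\phi^{3b+4}\sqrt5^{\,-b-3},\qquad
 \Phi(7\pi/5)=-4\phi^{-3b-2}\sqrt5^{\,b-1}.
\]
Since $\Phi$ is a rational function of $e^{i\theta}$ over $\Q$, its sum over
$\mathcal A$ is twice the sum of the traces of these two numbers from
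$\Q(\sqrt5)$ to $\Q$. In terms of the Fibonacci numbers $\mathsf F_e$,
\begin{equation}\label{eq:five}
 2\cdot5^{(b+2)/2}\,\tau(5,5,b)=\mathsf F_{3b+4}+5^{b+1}\mathsf F_{3b+2}.
\end{equation}

\subsection{Dimensions up to sixty-three}\label{sec:table}

Let $r$ be the odd member of $\{k-1,k-2\}$. Theorem~\ref{thm:main} applies
with $\mu=(9^r-1)/2=4\mu'$, where $\mu'$ is odd. It gives all of $4\,bP_{4k}$
whenever $\mu'$ is prime to $|bP_{4k}|$. The factorizations are as follows.
\begin{center}\small
\begin{tabular}{rll}
\toprule
$k$&odd part of $|bP_{4k}|$&$\mu'$\\
\midrule
2&$7$&$1$\\
3&$31$&$1$\\
4&$127$&$7\cdot13$\\
5&$7\cdot73$&$7\cdot13$\\
6&$23\cdot89\cdot691$&$11^2\cdot61$\\
7&$8191$&$11^2\cdot61$\\
8&$7\cdot31\cdot151\cdot3617$&$547\cdot1093$\\
9&$43867\cdot131071$&$547\cdot1093$\\
10&$283\cdot617\cdot524287$&$7\cdot13\cdot19\cdot37\cdot757$\\
11&$7^2\cdot127\cdot131\cdot337\cdot593$&$7\cdot13\cdot19\cdot37\cdot757$\\
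12&$47\cdot103\cdot178481\cdot2294797$&$23\cdot67\cdot661\cdot3851$\\
13&$31\cdot601\cdot1801\cdot657931$&$23\cdot67\cdot661\cdot3851$\\
14&$7\cdot73\cdot9349\cdot262657\cdot362903$&$398581\cdot797161$\\
15&$233\cdot1103\cdot1721\cdot2089\cdot1001259881$&$398581\cdot797161$\\
16&$37\cdot683\cdot305065927\cdot2147483647$
  &$7\cdot11^2\cdot13\cdot31\cdot61\cdot271\cdot4561$\\
\bottomrule
\end{tabular}
\end{center}
The only common prime is $7$, for $k=5$ and $k=11$. In these cases
$V=\mathcal H_5\oplus\HH^b$ with $b=2$ or $8$, and the same representation
also admits the twist with $m=5$. Since $5^{b+1}\equiv-1\pmod7$, the right
side of \eqref{eq:five} is congruent to $\mathsf F_{3b+3}$ modulo $7$. Neither
$\mathsf F_9=34$ nor $\mathsf F_{27}=196418$ is divisible by $7$. By
Proposition~\ref{prop:signature}, the group $\Star(V)$ also contains the
$7$-primary part of $bP_{4k}$. Hence it contains $4\,bP_{4k}$. This proves
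Corollary~\ref{cor:main}(3).

\appendix
\section{The curvature of a star sphere}\label{app:curvature}

We prove Theorem~\ref{thm:star}. The method is that of He, Liu and
Yau~\cite{HLY26}, in the generality of \cite[Sections 4 and 5]{DHZ26}. We use
a single smooth profile in place of their gluing step.

Give $S^n$ polar coordinates $(s,x)\in[0,L]\times S(V)$, where $L>\pi/2$ is
chosen below. Form a principal $K$-bundle $\mathcal P$ from the trivial
bundles over $\{s<\pi/3\}$ and $\{s>\pi/6\}$, with transition
$(s,x,q)\mapsto(s,x,\alpha(x)^{-1}q)$. The \emph{star action}
$p\star(s,x,q)=(s,px,pq)$ is well defined and free, and it commutes with the
principal right action. In the quotient coordinate $y=q^{-1}x$, the transition
is $f_\alpha$. Thus $\mathcal P/\star=\Sigma_\alpha$, and the principal action
induces the $K$-action on $\Sigma_\alpha$.

Interpolate between the two product connections by a cutoff in $s$. This
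gives a star-invariant connection $\vartheta$ that is the second product
connection for $s\ge\pi/4$. Let $h$ be the unit round metric on $S(V)$, and
give $K$ curvature one. Both actions preserve the metric
\[
 ds^2+F(s)^2h+r(s)^2|\vartheta|^2,\qquad
 r=\varepsilon\exp(\varepsilon^2u(s)).
\]
By O'Neill's formula~\cite{O66}, it suffices to make the curvature positive on
planes orthogonal to the star orbits.

\subsection{The region containing the twist}

On $[0,\pi/3]$ take $F=\sin s$ and $u=A\cos s$, where $A\ge1$. Then
$\Hess u\le-A/2$. For small $\varepsilon$, depending on $A$, the function
$\psi=\log r$ satisfies
\[
 \varepsilon\le r\le2\varepsilon,\qquad |d\psi|\le\varepsilon,\qquad
 -r^{-1}\Hess r\ge(A/2-1)\varepsilon^2.
\]
In this subsection, $i,j,k,l$ are base indices and $a,b,c,d$ are fibre
indices. Let $\omega^i$ be an orthonormal base coframe, with connection forms
$\bar\omega^i_j$, and put $\omega^a=r\vartheta^a$. Let $\Omega$ be the
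curvature of $\vartheta$, and let $c_{abc}$ be the structure constants of $K$.
The Levi-Civita connection forms are
\[
 \omega^a_i=\psi_i\omega^a+\tfrac r2\Omega^a_{ij}\omega^j,\qquad
 \omega^i_j=\bar\omega^i_j-\tfrac r2\Omega^a_{ij}\omega^a,\qquad
 \omega^a_b=-\tfrac1{2r}c_{abc}\omega^c.
\]
The second structure equation gives the components of the curvature form on
bivectors; compare \cite[Lemma 4.1]{DHZ26}:
\begin{align*}
 R_{ijkl}&=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}+O(\varepsilon^2),
   &R_{ijka}&=O(\varepsilon),\\
 R_{iajb}&=-r^{-1}(\Hess r)_{ij}\delta_{ab}
      +\tfrac14c_{abc}\Omega^c_{ij}\cdot(\pm1)+O(\varepsilon^2),
   &R_{ijab}&=O(1),\\
 R_{abcd}&=(r^{-2}-|d\psi|^2)(\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}),
   &R_{iabc}&=O(\varepsilon^2).
\end{align*}
The sign in the second line is a fixed convention and plays no role. The
implied constants depend on bounds for $\Omega$ and $\nabla\Omega$, but not on
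$A$.

Split a decomposable bivector into its base, mixed and fibre parts
$\xi,\chi,\nu$. Decomposability gives
$\chi_{ia}\chi_{jb}-\chi_{ib}\chi_{ja}=\xi_{ij}\nu_{ab}$. The term linear in
$\Omega$ in $R_{iajb}$ is skew in $a,b$, so it contributes only
$O(|\xi||\nu|)$. For a constant $c_0$ independent of $A$, the curvature
numerator is therefore at least
\[
 (1-c_0\varepsilon^2)|\xi|^2+\Bigl(\frac A2-c_0\Bigr)\varepsilon^2|\chi|^2
 +\Bigl(\frac1{4\varepsilon^2}-1\Bigr)|\nu|^2
 -c_0\bigl(\varepsilon|\xi||\chi|+|\xi||\nu|+\varepsilon^2|\chi||\nu|\bigr).
\]
In the variables $(z_1,z_2,z_3)=(|\xi|,\varepsilon|\chi|,|\nu|/\varepsilon)$,
this form converges as $\varepsilon\to0$ to
\[
 z_1^2-c_0z_1z_2+(A/2-c_0)z_2^2+z_3^2/4.
\]
Fix $A$ so that the limit is positive definite. For small $\varepsilon$, every
plane over $\{s\le\pi/3\}$ then has positive curvature.

\subsection{The region with flat connection}

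For $s\ge\pi/3$ the metric is a doubly warped product. Let $\Lambda$ bound the
norms of the action maps $\im\HH\to T_xS(V)$. A vector orthogonal to the star
orbit has orthonormal components $(t,X,\mathcal TX)$, where $\mathcal T$ is
linear and $\|\mathcal T\|\le\Lambda F/r$. For two independent such vectors,
put
\[
 w=t_1X_2-t_2X_1,\qquad
 M=X_1\otimes\mathcal TX_2-X_2\otimes\mathcal TX_1.
\]
Then $w$ and $X_1\wedge X_2$ do not both vanish, and
$|M|^2\le2\|\mathcal T\|^2|X_1\wedge X_2|^2$. The curvature numerator is
\[
 -\frac{F''}F|w|^2-\frac{r''}r|\mathcal Tw|^2
 +\frac{1-F'^2}{F^2}|X_1\wedge X_2|^2
 +\frac{1-r'^2}{r^2}|\mathcal TX_1\wedge\mathcal TX_2|^2
 -\frac{F'r'}{Fr}|M|^2.
\]
As $\varepsilon\to0$, we have $r'\to0$, $r'/r^3\to u'$ and $r''/r^3\to u''$
uniformly. On a compact interval where $F>0$, it is therefore enough to arrange
\begin{equation}\label{eq:profile}
 -F''/F>\Lambda^2F^2\max\{u'',0\},\qquad
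 1-F'^2>2\Lambda^2F^3\max\{F'u',0\}.
\end{equation}

Choose $\delta>0$ with $4\delta^2+4\Lambda^2A\delta<1$. Let $\kappa$ be smooth
and nonincreasing, equal to $1$ on $[0,\pi/2]$ and to $\delta^2$ on
$[\pi/2+\delta,\infty)$. Solve $F''+\kappa F=0$ with $F(0)=0$ and $F'(0)=1$.
Let $L_0>\pi/2+\delta$ be the first positive zero of $F$. At $\pi/2+\delta$ we
have $|F'|\le\delta$, and from there on $F'^2+\delta^2F^2$ is constant. Hence
$0\le F\le1$ and $|F'|\le2\delta$ on $[\pi/2,L_0]$.

Choose $\eta>0$ with $L_0-2\eta>\pi/2+\delta$ and $32\Lambda^2A\eta<1$. Extend
$u$ smoothly so that $u'$ decreases to $-A$ on $[\pi/3,\pi/2]$ and equals $-A$
until $L_0-2\eta$. Then let $u'$ increase to $0$ at $L_0-\eta$, with
$u''\le2A/\eta$, and keep $u$ constant afterwards.

Where $u''>0$ we have $F\le4\delta\eta$. Thus
$\Lambda^2F^2u''\le32\Lambda^2A\eta\,\delta^2<\delta^2=\kappa$, which gives
the first inequality in \eqref{eq:profile}. The second holds on
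$[\pi/3,\pi/2]$ because $F'u'\le0$. It holds on $[\pi/2,L_0-\eta]$ by the
choice of $\delta$.

On the last interval $r$ is constant. Here we round off the conical end of $F$
in the usual way. Join it, with matching value and slope, to an arc
$\lambda^{-1}\sin\lambda(L-s)$ with $\lambda$ large, and smooth the junction
keeping $F''<0$. The base is then smooth and positively curved on this
interval. The total space is locally the product of the base with a round
$S^3$, and planes orthogonal to the star orbits project injectively to the
base. They therefore have positive curvature. Taking $\varepsilon$ small
completes the proof. \qed

\end{document}
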